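# Ricci flow with Ricci curvature and volume bounded below has no finite-time singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Ricci flow on a closed manifold of any dimension extends smoothly past a finite time if its Ricci curvature and its volume stay bounded below. This answers a question of X. Chen and F. Yuan. On a manifold with no metric of positive scalar curvature, the lower Ricci bound alone suffices. Both results follow from a scale-invariant extension criterion. The main ingredient is a monotonicity property of the mass of nonnegative linearized Ricci tensors on singular Ricci-flat cones.

## 1. Introduction

Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, and $g_t$ solves $\partial_tg=-2\operatorname{Ric}$. We write $R$ for the scalar curvature.

### Previous results

A flow on $[0,T)$ with $T<\infty$ extends past $T$ if $|\mathrm{Rm}|$ is bounded (Hamilton [Ha]), or if $|\operatorname{Ric}|$ is bounded (Šešum [S]). B. Wang [W2] weakened the second condition to $|\operatorname{Ric}|\le\eta/(T-t)$ with $\eta$ small. A lower Ricci bound alone does not suffice, as the shrinking sphere shows. Chen and Yuan [CY] asked whether a singularity can occur if

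$$\operatorname{Ric}(g_t)\ge-Ag_t\quad\text{and}\quad\operatorname{Vol}(M,g_t)\ge A^{-1}\qquad\text{for all }t\in[0,T).\tag{1.1}$$

The following was known.

* There is no singularity if $n=3$ (Chen–Yuan [CY]), if the flow is Kähler (Z. Zhang [Zz]), or if in addition $R\in L^{(n+2)/2}(M\times[0,T))$ (B. Wang [W1]).
* Hallgren [H] proved that under (1.1) all tangent flows are Ricci-flat cones. For simply connected four-manifolds he proved that the flow converges to a $C^0$ orbifold, but did not exclude orbifold points. Deng, Wang and Zhang [DWZ] recently obtained a corresponding description of tangent flows at infinity of ancient solutions.

Recent preprints [O1, O2] show that a bound on $R$ implies extension in dimension four, and does not in high dimensions. They do not bear on (1.1), where an upper bound on $R$ is exactly what is missing. To our knowledge, the question of Chen and Yuan was open in every dimension $n\ge4$.

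### New results

**Theorem A.** *A Ricci flow on $M\times[0,T)$, $T<\infty$, that satisfies (1.1) extends smoothly past $T$.*

**Corollary.** *Suppose that $M$ admits no metric of positive scalar curvature. Then a Ricci flow on $M\times[0,T)$, $T<\infty$, extends past $T$ whenever its Ricci curvature is bounded below.*

We say that a metric $g$ is **$v$-controlled at scale $\ell$** if $\operatorname{Ric}\ge-\ell^{-2}g$ and $\operatorname{Vol}B(x,r)\ge vr^n$ for all $x$ and all $r\le\ell$. It is then $v$-controlled at every smaller scale.

**Theorem B.** *For every $v>0$ there is $L=L(n,v)$ with the following property. If $g_t$ is $v$-controlled at scale $L\sqrt{T-t}$ for all $t<T$ close to $T$, then the flow extends smoothly past $T$.*

Thus the Ricci curvature may tend to $-\infty$ at a small multiple of the Type I rate, and no upper curvature bound is assumed. Combined with Perelman's noncollapsing theorem, Theorem B contains the extension criteria of Šešum and Wang for $|\operatorname{Ric}|$ quoted above. The shrinking sphere shows that $L$ must depend on $v$.

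The main estimate says that scalar curvature which is small at a single point forces the Ricci curvature to be small nearby at an earlier time.

**Theorem C.** *For all $v,D,\varepsilon>0$ there is $\delta=\delta(n,v,D,\varepsilon)>0$ with the following property. Let $g_t$, $t\in[-2,2]$, be $v$-controlled at scale $1$, with $\operatorname{Ric}\ge-\delta g$. If $R(y,1)\le\delta$ at one point $y$, then $|\operatorname{Ric}|(x,0)\le\varepsilon$ whenever $d_{g_1}(x,y)\le D$.*

### The idea

Our argument resembles that of Lopez and Ozuch [LO], who classify spin ALE ancient flows. They use Perelman's entropy to compare the flow with its asymptotic cone, and identify the leading deviation at large scales as a mass. That comparison gives the mass one sign, and positivity of curvature gives it the other. The mass therefore vanishes, and the flow is static.

Here too, entropy reduces the problem to a perturbation of a Ricci-flat space. However, our cones may have non-isolated singularities, and we have no decay rate and no spin structure, so the expansion in [LO] is unavailable. We instead apply a similar two-sign argument to the infinitesimal deviation, which is a limit of normalized Ricci tensors.

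Proposition 3.3 shows that the normalized mass of a stationary tensor of this kind is monotone in the radius. Small scales then force the mass to be nonnegative, and large scales force it to be nonpositive. The local form of this fact shows that the singular set cannot act as a source of scalar curvature (Theorem 3.1). Sections 4 and 5 transfer this to the nonlinear flow. Sections 6 and 7 prove the extension theorems.

## 2. Results used

We write $d_t$, $B_t(x,r)$, $|\cdot|_t$ and $dg_t$ for the distance, balls, volume and measure of $g_t$. The curvature radius

$$\rho(x,t)=\sup\{r\le1:\ |\mathrm{Rm}|\le r^{-2}\text{ on }B_t(x,r)\}$$

is $1$-Lipschitz in $x$. If $\operatorname{Ric}\ge-\kappa(t)g$, then

$$d_t\le\exp\Big(\int_s^t\kappa\Big)\,d_s\qquad\text{for }s\le t.\tag{2.1}$$

Unless stated otherwise, the constants $c,C>0$ depend only on $n$ and $v$.

**(T1) Limit spaces** [Co, CC]. Pointed complete manifolds that are $v$-controlled at scale $1$ subconverge in the Gromov–Hausdorff sense, and their volumes converge to Hausdorff measure. Almost every point of the limit has Euclidean tangent cones. The limit satisfies the Sobolev inequality

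$$\|\psi\|_{2n/(n-2)}^2\le C\int(|\nabla\psi|^2+\psi^2).$$

If the lower Ricci bounds tend to zero, then $r^{-n}|B(x,r)|$ is nonincreasing in the limit. If it is constant, the limit is a metric cone with vertex $x$.

**(T2) Pseudolocality** ([P, Theorem 10.1] with [CM, Theorem 1.1]; see also [TW]). There is $\delta_0=\delta_0(n)\in(0,1)$ such that the following holds. Suppose

$$\operatorname{Ric}(g_s)\ge-\delta_0^4r^{-2}g_s,\qquad|B_s(y,r/\delta_0)|_s\ge(1-\delta_0)\,\omega_n(r/\delta_0)^n.$$

Then $|\mathrm{Rm}|\le2/(t-s)$ on $B_t(y,\sqrt{t-s})$, at each time $t\in(s,s+r^2]$ at which the flow is defined.

**(T3) Partial regularity** [H, Theorems 2.3 and 1.8(i)]. There are $c_0,\Lambda$, depending on $n$ and $v$, such that the following holds for flows that are $v$-controlled at scale $1$ on $[t-1,t+1]$.

* (a) If $r\le\rho(x,t)$, then $|\mathrm{Rm}|\le(c_0r)^{-2}$ on $B_t(x,c_0r)\times[t-(c_0r)^2,t+(c_0r)^2]$.
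* (b) For $r,s\in(0,1]$, we have $|\{\rho(\cdot,t)<sr\}\cap B_t(x,r)|_t\le\Lambda s^3r^n$.

Hallgren proves (b) with $s^4$ in place of $s^3$, for $r\le r_0(n,v)$. The remaining radii follow by covering.

**(T4) Heat kernels.** Let $K(x,t;y,s)$ be the heat kernel of the flow, and let $\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s$.

* (a) If $R\ge-C_0/(t-s)$ on $M\times[s,t]$, then $K(x,t;y,s)\le C(n,C_0)/|B_t(x,\sqrt{t-s})|_t$ [B, Theorems 7.1 and 8.1].
* (b) We have $\iint d_s^2\,d\nu_{x,t;s}\,d\nu_{x,t;s}\le C(n)(t-s)$. The $1$-Wasserstein distance $W_s$, with respect to $d_s$, between two conjugate heat flows of probability measures is nondecreasing in $s$ [B, §§2–3].
* (c) If $0<u\le A$ solves the heat equation on $M\times[s,t]$, then $|\nabla\sqrt{\log(A/u)}|\le\frac12(t-s)^{-1/2}$ at time $t$ [Zq1].
* (d) We have $K(x,t;y,s)\ge(4\pi(t-s))^{-n/2}e^{-\ell}$, where $\ell$ is the reduced distance from $(x,t)$ to $(y,s)$ [P, Corollary 9.5].

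We combine these as in [Zq2].

**Lemma 2.1.** *Let $\tau=t-s$, and suppose the flow is $v$-controlled at scale $\sqrt\tau/2$ on $[s,s+\tau/2]$. Then*

$$c\,\tau^{-n/2}\exp\Big(-\frac{d_t(x,y)^2}{\tau}-\int_s^tR_+(y,t')\,dt'\Big)\le K(x,t;y,s)\le C\tau^{-n/2}.$$

*Proof.* Let $u=K(\cdot,\cdot\,;y,s)$. By (a), $u\le A:=C\tau^{-n/2}$ at time $s+\tau/2$. The maximum principle gives the same bound at later times. By (c) on $[s+\tau/2,t]$,

$$u(x,t)\ge A^{-1}u(y,t)^2e^{-d_t(x,y)^2/\tau}.$$

The constant path at $y$ gives $\ell\le\frac12\int_s^tR_+(y,t')\,dt'$. Now apply (d) to $u(y,t)$. ∎

## 3. The linearized equation on singular Ricci-flat spaces

Let $\mathcal X$ be the class of spaces $X$, equipped with a $1$-Lipschitz function $\rho:X\to[0,1]$, that have the following properties.

1. $X$ is a pointed limit of complete $n$-manifolds that are $v$-controlled at scale $1$ and whose lower Ricci bounds tend to zero.
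2. The set $\mathcal R=\{\rho>0\}$ is locally isometric to a smooth Ricci-flat $n$-manifold, and $|\mathrm{Rm}|\le\rho^{-2}$ on it.
3. For all $x\in X$ and $r,s\in(0,1]$, we have $|\{\rho<sr\}\cap B(x,r)|\le\Lambda s^3r^n$.

The class is preserved by the rescalings $(d,\rho)\mapsto(d/r,\min\{1,\rho/r\})$ with $r\le1$. It is compact under pointed convergence, by (T1) and Arzelà–Ascoli. The convergence is smooth on the set $\mathcal R$ of the limit, by compactness for noncollapsed Einstein metrics of bounded curvature.

The complement of $\mathcal R$ has measure zero. All integrals in this section are taken over $\mathcal R$. The cutoff functions $\eta_s=\min\{1,(\rho/s-1)_+\}$ vanish on $\{\rho\le s\}$ and tend to $1$ on $\mathcal R$ as $s\to0$. By property 3,

$$\int_B|\nabla\eta_s|^2\to0\qquad\text{for every ball }B.\tag{3.1}$$

Call a smooth symmetric $2$-tensor $k$ on an open subset of $\mathcal R$ **admissible** if

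$$k\ge0\qquad\text{and}\qquad\operatorname{div}k=\tfrac12\,d\operatorname{tr}k.$$

Then $|k|\le\operatorname{tr}k$. The Lichnerowicz Laplacian on $\mathcal R$ is $\Delta_Lk=\Delta k+2\mathrm{Rm}(k)$, and $\operatorname{tr}\Delta_Lk=\Delta\operatorname{tr}k$.

**Theorem 3.1.** *Let $X\in\mathcal X$. Let $h(t)$, $|t|<\frac12$, be a smooth family of admissible tensors on $\mathcal R\cap B(x,4)$ with $\partial_th=\Delta_Lh$. Then*

$$\sup_{(\mathcal R\cap B(x,1))\times[-\frac14,\frac14]}\operatorname{tr}h\le C\int_{-1/2}^{1/2}\int_{B(x,4)}\operatorname{tr}h.$$

The trace of $h$ solves the heat equation on $\mathcal R$, but this alone is not enough. For example, $r^{-2}$ is positive, harmonic and locally integrable on the regular part of $\mathbb R^4/\Gamma$.

### Integration by parts

**Lemma 3.2.** *Let $u\ge0$ be smooth on $\mathcal R\cap B(x,1)$, with $\int_{B(x,1)}(u+|\Delta u|)\le1$. Let $\beta<1$.*

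* (a) *We have $\int_{B(x,\beta)}\big(u^{\frac{n-1}{n-2}}+|\nabla u|\big)\le C(n,v,\beta)$.*
* (b) *Let $Y$ be a smooth vector field on $\mathcal R$ that vanishes outside $B(x,\beta)$. If $|Y|\le C'u$ for some $C'$ and $\operatorname{div}Y\in L^1$, then $\int\operatorname{div}Y=0$.*
* (c) *Let $\phi\ge0$ be smooth on $\mathcal R$ and vanish outside $B(x,\beta)$. If $\phi$, $\nabla\phi$ and $\Delta\phi$ are bounded, then $\int u\Delta\phi\le\int\phi\Delta u$.*

*Proof.* (a) Put $p=1-1/n$, $w=1+u$ and $w_A=\min\{w,A\}$ for $A>1$. Let $0\le\psi\le1$ be Lipschitz with compact support in $\mathcal R\cap B(x,1)$. Multiply $\Delta u$ by $\psi^2(w^{p-1}-A^{p-1})_+$, integrate by parts, and use Young's inequality. This gives

$$\int\psi^2|\nabla w_A^{p/2}|^2\le C\int_{B(x,1)}|\Delta u|+C\int w_A^p|\nabla\psi|^2.$$

Take $\psi=\chi\eta_s$, where $\chi$ is a Lipschitz cutoff equal to $1$ on $B(x,\beta)$. Apply the Sobolev inequality to $\psi w_A^{p/2}$. Let $s\to0$, using (3.1), and then let $A\to\infty$. We obtain

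$$\int_{B(x,\beta)}\big(w^{\frac{n-1}{n-2}}+|\nabla w^{p/2}|^2\big)\le C(n,v,\beta).$$

Finally, $|\nabla u|=\frac2pw^{1-p/2}|\nabla w^{p/2}|$ and $2-p\le\frac{n-1}{n-2}$. So Cauchy–Schwarz bounds $\int|\nabla u|$.

(b) Put $\zeta_A=(1-u/A)_+$. Then $\int\operatorname{div}(\eta_s\zeta_AY)=0$. The terms containing derivatives of the cutoffs are bounded by

$$C'A\int_{B(x,\beta)}|\nabla\eta_s|+C'\int_{B(x,\beta)}\min\{u/A,1\}\,|\nabla u|.$$

Let $s\to0$ and then $A\to\infty$, using (a) and dominated convergence.

(c) Integration by parts produces the term $A^{-1}\int_{\{u<A\}}\phi\eta_s^2|\nabla u|^2$, which absorbs the cross term containing $\nabla\eta_s$. Thus

$$\int\phi\eta_s^2\zeta_A\Delta u\ge-A\int\phi|\nabla\eta_s|^2-\int\eta_s^2\zeta_A\langle\nabla\phi,\nabla u\rangle.$$

The same limits give $\int\phi\Delta u\ge-\int\langle\nabla\phi,\nabla u\rangle$. By (b) with $Y=u\nabla\phi$, the right side equals $\int u\Delta\phi$. ∎

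By homogeneity, (b) and (c) hold whenever $u$ and $\Delta u$ are integrable.

### Monotonicity of the mass on cones

Let $X\in\mathcal X$ be a metric cone with vertex $o$, and put $r=d(o,\cdot)$. For $F\in L^1(B(o,1))$, define a function $\overline F$ on $(-\infty,0)$ by requiring

$$\int F\,\phi(\log r)=\int_{-\infty}^0\overline F(\xi)\,\phi(\xi)\,e^{n\xi}\,d\xi$$

for all test functions $\phi$. Up to a constant factor, $\overline F(\xi)$ is the average of $F$ over the sphere $\{r=e^\xi\}$.

**Proposition 3.3.** *Let $k$ be admissible on $\mathcal R\cap B(o,1)$, with $\Delta_Lk=0$ and $S=\operatorname{tr}k\in L^1$. Then $\overline S$ is concave. Consequently,*

$$\theta^{-n}\int_{B(o,\theta)}S\le C(n)\log(1/\theta)\int_{B(o,1)}S\qquad\text{for }\theta\le e^{-2}.\tag{3.2}$$

*Proof.* On a metric cone, $r^2/2$ has second derivative $1$ along unit speed geodesics. Hence it is smooth on $\mathcal R$, and $V=\nabla(r^2/2)$ satisfies $\nabla V=\mathrm{Id}$. It follows that $\mathrm{Rm}(\cdot,\cdot)V=0$, so $(\Delta k)(V,V)=(\Delta_Lk)(V,V)=0$.

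Put $q=k(V,V)$, so that $0\le q\le r^2S$. The Bianchi identity gives

$$\operatorname{div}(k(V))=\tfrac12V(S)+S,$$

$$\Delta q=(\Delta k)(V,V)+4(\operatorname{div}k)(V)+2S=2V(S)+2S.$$

Since $\Delta S=0$, Lemma 3.2(a) shows that $\nabla S$ is integrable on each $B(o,\beta)$ with $\beta<1$. So is $\Delta q$.

Let $\phi=\phi(\log r)$ with $0\le\phi\in C_c^\infty(-\infty,0)$. Then $\nabla\phi=r^{-2}\phi'V$ and $\Delta\phi=r^{-2}(\phi''+(n-2)\phi')$. Apply Lemma 3.2(b) to $\phi SV$ and to $\phi\,k(V)$. Apply Lemma 3.2(c) to $q$ on a slightly smaller ball, rescaled to unit size. We get

$$\int\phi\,V(S)=-\int S\,(\phi'+n\phi),$$

$$-\int r^{-2}q\,\phi'=\int\phi\,\big(\tfrac12V(S)+S\big),$$

$$\int r^{-2}q\,\big(\phi''+(n-2)\phi'\big)\le\int\phi\,\big(2V(S)+2S\big).$$

Put $u=\overline S$, $w=\overline{r^{-2}q}$ and $\partial=d/d\xi$. The first identity says that $\overline{V(S)}=\partial u$ as distributions. The other two relations then say

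$$(\partial+n)w=\tfrac12(\partial+2)u,\qquad(\partial+2)(\partial+n)w\le2(\partial+1)u.$$

Eliminating $w$ gives $(\partial+2)^2u\le4(\partial+1)u$, which is $\partial^2u\le0$.

Since $u$ is concave and nonnegative on $(-\infty,0)$, the ratio $u(\xi)/|\xi|$ is nondecreasing in $\xi$. For $\xi\le-2$ we therefore have

$$u(\xi)\le|\xi|\int_{-2}^{-1}u\le e^{2n}|\xi|\int_{B(o,1)}S.$$

Integrating against $e^{n\xi}d\xi$ over $(-\infty,\log\theta)$ proves (3.2). ∎

*Remark.* By the Bianchi identity, the ADM flux of $k$ is

$$m(r)=\int_{\partial B(o,r)}(\operatorname{div}k-d\operatorname{tr}k)(\partial_r)=-\tfrac12r^{n-2}u'(\log r).$$

So the proposition says that $r^{2-n}m(r)$ is nondecreasing. Nonnegativity of $u$ as $r\to0$ forces $m\ge0$. If $k$ is defined on the whole cone, nonnegativity as $r\to\infty$ forces $m\le0$. This is the two-sign argument of the introduction, and (3.2) is its local form.

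### From cones to general spaces

As in quantitative stratification [CN], we use that all but boundedly many scales are almost conical.

**Proposition 3.4.** *Let $X\in\mathcal X$, and let $k$ be admissible on $\mathcal R\cap B(x,1)$. Put*

$$a(r)=r^{-n}\int_{B(x,r)}\operatorname{tr}k,\qquad f(r)=r^{2-n}\int_{B(x,r)}|\Delta_Lk|.$$

*Let $b\ge\frac12$. If $a(1)\le1$ and $f(r)\le r^{-b}$ for all $r\le1$, then $a(r)\le Cr^{-b}$ for all $r\le1$.*

*Proof.* Fix $\theta=\theta(n)\le e^{-2}$ so that the factor in (3.2) is less than $\frac12\theta^{-1/2}$. Put $\Theta(r)=r^{-n}|B(x,r)|$. Call a scale $r$ *$\delta$-conical* if $\Theta(\delta r)\le(1+\delta)\Theta(r/\delta)$.

We claim that there is $\delta=\delta(n,v)\in(0,1)$ such that, at every $\delta$-conical scale $r\le1$,

$$a(\theta r)\le\tfrac12\theta^{-1/2}\big(a(r)+\delta^{-1}f(r)\big).\tag{3.3}$$

Otherwise there are counterexamples $(X_i,x_i,k_i)$ with $\delta_i\to0$. Rescale so that $r=1$ and $a_i(1)+\delta_i^{-1}f_i(1)=1$. A subsequence of $(X_i,x_i)$ converges to some $(X,o)$ in $\mathcal X$, which is a cone by (T1).

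By Lemma 3.2(a), the $k_i$ are bounded in $L^{(n-1)/(n-2)}$ on each ball $B(x_i,\beta)$ with $\beta<1$. They therefore subconverge weakly, locally on $\mathcal R\cap B(o,1)$, to a tensor $k\ge0$ with $\int\operatorname{tr}k\le1$. Since $f_i(1)\to0$, we have $\Delta_Lk=0$ weakly. Thus $k$ is smooth, and it is admissible.

The same bound makes the functions $\operatorname{tr}k_i$ uniformly integrable. By property 3, no part of their integrals is lost near $\{\rho=0\}$. Hence

$$\theta^{-n}\int_{B(o,\theta)}\operatorname{tr}k=\lim a_i(\theta)\ge\tfrac12\theta^{-1/2}.$$

This contradicts (3.2) and proves (3.3).

On $(0,1]$ the function $\Theta$ is monotone, with values in $[v,\omega_n]$. The intervals $[\delta\theta^j,\theta^j/\delta]$ have bounded overlap, and only boundedly many are not contained in $(0,1]$. So at most $N=N(n,v)$ of the scales $\theta^j$, $j\ge0$, fail to be $\delta$-conical.

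Put $y_j=\max\{\theta^{jb}a(\theta^j),\delta^{-1}\}$. If $\theta^j$ is $\delta$-conical, then (3.3) gives $y_{j+1}\le y_j$. In all cases $y_{j+1}\le\theta^{-n}y_j$. Thus $y_j\le\theta^{-nN}\delta^{-1}$ for all $j$. Intermediate radii cost one more factor $\theta^{-n}$. ∎

### Proof of Theorem 3.1

Put $S=\operatorname{tr}h$. We may assume that $\iint S\le1$. Below, $J$ denotes a compact subinterval of $(-\frac12,\frac12)$.

*Step 1: a Morrey estimate.* We show, for $b=n,\,n-\frac12,\dots,\frac12$ and every $J$, that

$$\int_J\int_{B(y,r)}S\le C_J\,r^{n-b}\qquad\text{for }y\in B(x,3),\ r\le1.\tag{3.4}$$

This is trivial for $b=n$. Suppose it holds for $b+\frac12$ and all $J$. Choose $0\le\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi=1$ on $J$, and put $k=\int\chi h\,dt$. Then $k$ is admissible, and $\Delta_Lk=-\int\chi'h\,dt$. The induction hypothesis gives

$$r^{2-n}\int_{B(y,r)}|\Delta_Lk|\le C_J\,r^{3/2-b}\le C_J\,r^{-b}.$$

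Proposition 3.4 now gives (3.4) for $b$.

*Step 2: the singular set is negligible.* Let $s$ be small. By property 3 and the lower volume bound, $\{\rho<2s\}\cap B(x,2)$ is covered by $Cs^{3-n}$ balls of radius $s$. So (3.4) with $b=\frac12$ gives

$$\int_J\int_{\{\rho<2s\}\cap B(x,2)}S\le C_J\,s^{5/2}.$$

The function $S$ solves the heat equation on $\mathcal R$. The mean value inequality on cylinders of radius comparable to $\rho$ gives $S\le C_J\rho^{-n-2}$ on $(\mathcal R\cap B(x,2))\times J$. With $p=1+\frac1{4(n+2)}$, it follows that

$$\int_J\int_{\{s\le\rho<2s\}\cap B(x,2)}S^p\le C_J\,s^{9/4}.$$

Therefore

$$S\in L^p(B(x,2)\times J),\qquad\int_J\int_{B(x,2)}(1+S)^p|\nabla\eta_s|^2\to0\quad\text{as }s\to0.\tag{3.5}$$

*Step 3: Moser iteration.* Let $\Phi$ be smooth, positive, increasing and convex, with at most linear growth. Then $w=\Phi(S)$ is a subsolution of the heat equation. Testing with $\psi^2w^{p-1}$ and applying the Sobolev inequality gives the usual estimate

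$$\Big(\iint(\psi^2w^p)^{1+\frac2n}\Big)^{\frac n{n+2}}\le C\iint\big(\psi^2+|\nabla\psi|^2+|\psi\,\partial_t\psi|\big)w^p.\tag{3.6}$$

Here $\psi$ is Lipschitz with compact support in $(\mathcal R\cap B(x,2))\times(-\frac12,\frac12)$, and $C$ does not depend on $\Phi$.

Replace $\psi$ by $\psi\eta_s$ and use (3.5). This shows that (3.6) also holds when the support of $\psi$ meets $X\setminus\mathcal R$. By approximation, it then holds for $w=S^m$ with $m\ge1$.

Iterating with $m=(1+\frac2n)^j$ shows that $S$ is locally bounded on $B(x,2)\times(-\frac12,\frac12)$. It also gives

$$\sup_{Q'}S\le Cd^{-(n+2)/p}\|S\|_{L^p(Q)}$$

for interior cylinders $Q'\subset Q$ whose boundaries are at parabolic distance $d$. The standard absorption argument, using $\|S\|_p^p\le\|S\|_\infty^{p-1}\|S\|_1$, replaces $L^p$ by $L^1$. ∎

## 4. Static limits

A **normalized flow** is a Ricci flow on $M\times[-2,2]$ that is $v$-controlled at scale $1$, together with a number $\kappa\in(0,1]$ such that $\operatorname{Ric}\ge-\kappa g$. In this section and the next we put

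$$S=R+2n\kappa.$$

Then $S\ge n\kappa$, $|\operatorname{Ric}|\le S$, and $(\partial_t-\Delta)S=2|\operatorname{Ric}|^2$. In particular,

$$S(x,t)\ge\int K(x,t;z,s)\,S(z,s)\,dg_s(z)\qquad\text{for }s<t.\tag{4.1}$$

**Lemma 4.1.** *Let $(M_i,g_i,\kappa_i)$ be normalized flows. Suppose that $S(y_i,1)\to0$ and that $d_1(x_i,y_i)$ is bounded. Then a subsequence of $(M_i,g_i(-1),x_i)$ converges to some $(X,x)$ in $\mathcal X$.*

*Moreover, there are time-independent embeddings $\psi_i$ of an exhaustion of $\mathcal R$ into $M_i$, compatible with this convergence, such that $\psi_i^*g_i(t)$ converges to the static metric $g_X$ smoothly on compact subsets of $\mathcal R\times[-1,1]$.*

*Proof.* Note that $\kappa_i\to0$.

*Step 1: no volume is lost.* Fix $A\ge1$ and let $\Omega_i=B_{-1}(x_i,A)$. We claim that

$$\int_{-1}^1\int_{\Omega_i}S\,dg_t\,dt\to0.\tag{4.2}$$

Fix a large integer $N$, and put $\sigma=2/N$ and $t_j=-1+j\sigma$. For large $i$, (2.1) gives $\Omega_i\subset B_{t_j}(x_i,2A)$. Split this ball into the set $Z_i^j$ on which $\rho(\cdot,t_j)<\sqrt\sigma/c_0$ and its complement $G_i^j$. By (T3),

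$$|Z_i^j|_{t_j}\le C_A\sigma^{3/2},\qquad|G_i^j|_{t_j}\ge v/2,\qquad|\mathrm{Rm}|\le\sigma^{-1}\ \text{ on }G_i^j\times[t_j,t_{j+1}].$$

We argue by downward induction on $j$. Suppose there are points $y_i^{j+1}$, at bounded $d_{t_{j+1}}$-distance from $x_i$, with $S(y_i^{j+1},t_{j+1})\to0$. For $j+1=N$ this is the hypothesis.

Fix $t\in[t_j,t_{j+1})$. By Lemma 2.1, the kernel $K(y_i^{j+1},t_{j+1};\cdot,t)$ has a positive lower bound on $G_i^j$ that is independent of $i$. So (4.1) gives

$$\int_{G_i^j}S\,dg_t\to0.$$

Taking $t=t_j$ produces points $y_i^j\in G_i^j$ that continue the induction. Bounded convergence shows that the integral of $S$ over $G_i^j\times[t_j,t_{j+1}]$ tends to zero.

Since $\partial_t\,dg_t=-R\,dg_t$, the integral of $R$ over $Z_i^j\times[t_j,t_{j+1}]$ is at most $|Z_i^j|_{t_j}$. The contribution of $2n\kappa_i$ tends to zero. Thus the upper limit in (4.2) is at most $NC_A\sigma^{3/2}=2C_A\sigma^{1/2}$. Letting $N\to\infty$ proves (4.2).

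*Step 2: convergence.* Pass to a subsequence along which the slices at time $-1$ converge to $(X,x)$ and $\rho(\cdot,-1)$ converges to a function $\rho$. By (T3)(a), Shi's estimates and the volume bound, the convergence is smooth on $\mathcal R=\{\rho>0\}$. Let $\psi_i$ be the corresponding embeddings.

Let $Q\subset\mathcal R$ be compact. There is $r\in(0,1)$ such that, for large $i$ and all $z\in\psi_i(Q)$,

* $|\mathrm{Rm}|(z,t)\le r^{-2}$ for $|t+1|\le r^2$, and
* $|B_{-1}(z,r')|_{-1}\ge(1-\delta_0/2)\,\omega_nr'^n$ for $r'\le r/\delta_0$.

For $t\in[-1,1]$, the ball $B_t(z,r/\delta_0)$ contains $B_{-1}(z,e^{-2\kappa_i}r/\delta_0)$. By (4.2), the volume of the latter set changes by $o(1)$, uniformly in $z$ and $t$. So for large $i$, (T2) applies at $(z,t)$ and gives $|\mathrm{Rm}|(z,t+r^2)\le2r^{-2}$.

The curvature is therefore uniformly bounded on $\psi_i(Q)\times[-1-r^2,1+r^2]$. By Shi's estimates, $\psi_i^*g_i(t)$ subconverges smoothly to a Ricci flow on $\mathcal R\times[-1,1]$. By (4.2) and $|\operatorname{Ric}|\le S$, this flow is Ricci-flat, hence static. Property 3 follows from (T3)(b) and volume convergence. ∎

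## 5. Proof of Theorem C

Define the scale-invariant quantity

$$e(x,t,r)=r^2\min\{S(z,t+r^2):\ d_t(x,z)\le r\}.$$

Because it is a minimum, we can bound it above using a single regular point. This avoids any need to control $S$ near the singular set before passing to a limit.

**Lemma 5.1.** *There are $\varepsilon_0,\gamma\in(0,\frac12]$, depending only on $n$ and $v$, such that every normalized flow with $e(x,0,1)\le\varepsilon_0$ satisfies $e(x,0,\gamma)\le e(x,0,1)$.*

*Proof.* Consider any sequence of normalized flows with $\varepsilon_i=e(x_i,0,1)=S(y_i,1)\to0$, where $d_0(x_i,y_i)\le1$. Apply Lemma 4.1.

Let $Q\subset\mathcal R\cap B(x,4)$ be compact. On $\psi_i(Q)\times[-1,1]$ we have $R\to0$ uniformly. For large $i$, Lemma 2.1 therefore gives $K(y_i,1;z,t)\ge c$ for $z\in\psi_i(Q)$ and $|t|\le\frac12$. The constant $c$ does not depend on $Q$. By (4.1),

$$\int_{\psi_i(Q)}\varepsilon_i^{-1}S\,dg_t\le c^{-1}\qquad\text{for }|t|\le\tfrac12.\tag{5.1}$$

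The tensors $\varepsilon_i^{-1}\operatorname{Ric}$ solve the Lichnerowicz heat equation of $g_i(t)$ and satisfy the contracted Bianchi identity. By (5.1) and interior parabolic estimates, they subconverge smoothly on $(\mathcal R\cap B(x,4))\times(-\frac12,\frac12)$. The numbers $\kappa_i/\varepsilon_i\le1/n$ also subconverge. Hence

$$h=\lim\varepsilon_i^{-1}\psi_i^*(\operatorname{Ric}+2\kappa_ig_i)$$

is admissible and solves $\partial_th=\Delta_Lh$. Theorem 3.1 and (5.1) give

$$\operatorname{tr}h\le C_1=C_1(n,v)\qquad\text{on }(\mathcal R\cap B(x,1))\times[-\tfrac14,\tfrac14].$$

Fix $\gamma\le\frac12$ with $2C_1\gamma^2\le1$. This choice does not depend on the sequence. Take $z\in\mathcal R\cap B(x,\gamma/2)$. For large $i$, (2.1) gives $d_0(x_i,\psi_i(z))\le\gamma$, and so

$$e(x_i,0,\gamma)\le\gamma^2S(\psi_i(z),\gamma^2)\le2C_1\gamma^2\varepsilon_i\le\varepsilon_i.$$

Thus, for this $\gamma$, there is no sequence of counterexamples with $\varepsilon_i\to0$. ∎

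*Proof of Theorem C.* We may assume $\varepsilon\le1$. If the theorem fails, there are normalized flows with

$$S(y_i,1)\to0,\qquad d_1(x_i,y_i)\le D,\qquad S(x_i,0)>\varepsilon.$$

*Step 1: point selection.* Put $\alpha=\varepsilon/16$ and $r(z,t)=(\alpha/S(z,t))^{1/2}$. Then $r(x_i,0)<\frac14$. We seek a point $(x_i',t_i')$ such that, with $r_i=r(x_i',t_i')$,

$$S\le4\alpha r_i^{-2}\quad\text{on }\{(z,t):\ |t-t_i'|\le r_i^2,\ d_t(x_i',z)\le r_i\}.\tag{5.2}$$

Start at $(x_i,0)$. Whenever (5.2) fails, move to a point at which it fails. Each move at least halves $r$, so the process stops because $S$ is bounded on each flow. Summing the displacements and using (2.1), we find that $|t_i'|\le\frac14$, $r_i\le\frac14$, and $d_1(x_i',y_i)$ is bounded.

*Step 2: an upper bound for $e$.* Apply Lemma 4.1 with base points $x_i'$. Evaluating $S$ at the image of a regular point near the limiting base point gives $e(x_i',t_i',\frac12)\to0$. Repeated application of Lemma 5.1 to rescaled flows gives

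$$\sup_{j\ge0}\,e(x_i',t_i',\gamma^j/2)\to0.\tag{5.3}$$

*Step 3: a lower bound for $e$.* Translate time and rescale so that $t_i'=0$ and $r_i=1$. Drop the index $i$, and write $d=d_t(x',\cdot)$. Then $S(x',0)=\alpha$. On the set $\{|t|\le1,\ d\le1\}$ we have $|\operatorname{Ric}|\le S\le\frac14$. Hence, on this set,

$$(\partial_t-\Delta)S\le S,\qquad(\partial_t-\Delta)d^2\ge-C(n).$$

The second inequality holds in the barrier sense.

Let $\sigma\in(0,1)$ and $B=B_{-\sigma}(x',\frac12)$. Let $U$ solve the heat equation on $M$, starting at time $-\sigma$ from $(S-4d^2)_+$ on $\{d\le1\}$ and from zero elsewhere. These initial data are continuous and supported in $B$. The maximum principle on $\{-\sigma\le t\le0,\ d\le1\}$ gives

$$e^{-(t+\sigma)}S\le U+4d^2+C(n)(t+\sigma).$$

Evaluate this at $(x',0)$ and use the upper bound in Lemma 2.1:

$$e^{-1}\alpha\le C\sigma^{-n/2}\int_BS\,dg_{-\sigma}+C(n)\sigma.$$

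Fixing $\sigma=\sigma(n,\varepsilon)$ small, we get $\int_BS\,dg_{-\sigma}\ge c(n,v,\varepsilon)$.

By (2.1), $B\subset B_t(x',1)$ for $t\in[-\sigma,1]$. Thus $R\le\frac14$ on $B\times[-\sigma,1]$. Now (4.1) and the lower bound in Lemma 2.1 give

$$e(x',0,\lambda)\ge c(n,v,\varepsilon)>0\qquad\text{for all }\lambda\in[\gamma,1].$$

Before rescaling, one of the radii $\gamma^j/2$ lies in $[\gamma r_i,r_i]$. This contradicts (5.3). ∎

## 6. Proof of Theorem B

After translating time, we may assume that $g_t$ is $v$-controlled at scale $L\sqrt\tau$ for all $t\in[0,T)$, where $\tau=T-t$. We will increase $L$ finitely many times. By (2.1),

$$d_{t'}\le\Big(\frac{T-t}{T-t'}\Big)^{1/L^2}d_t\qquad\text{for }t\le t'<T.\tag{6.1}$$

**Lemma 6.1.** *There is $D=D(n,v)$ such that the following holds if $L\ge D$. For $x\in M$ and $t_0=T-\tau_0\ge T/2$, there is $y\in B_{t_0}(x,D\sqrt{\tau_0})$ with*

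$$|\mathrm{Rm}|\le2/\tau_0\quad\text{on }B_{t_0}(y,c\sqrt{\tau_0})\times[t_0,T).$$

*Proof.* There is $D_0(n,v)\ge1$ with the following property. If a metric is $v$-controlled at scale $D_0r$, then every ball of radius $D_0r$ contains a point satisfying the hypotheses of (T2) with parameter $r$. Otherwise, take counterexamples with $D_0\to\infty$, rescale so that $D_0r=1$, and pass to a limit. The limiting unit ball contains a point with Euclidean tangent cone. Volume convergence and Bishop–Gromov then give a contradiction.

Apply this at time $T-2\tau_0$ with $r=\sqrt{2\tau_0}$. We obtain a point $y$ with $|\mathrm{Rm}|\le2/\tau_0$ on $B_t(y,\sqrt{\tau_0})$ for all $t\in[t_0,T)$. By (6.1), $d_{t_0}(x,y)\le3D_0\sqrt{\tau_0}$. Lengths of curves in these balls change by a bounded factor. A continuity argument therefore shows that $B_{t_0}(y,c\sqrt{\tau_0})$ stays inside them. ∎

Next we construct a conjugate heat kernel based at the singular time, as in [MM], and show that it stays near its base point. Put $\tau_k=2^{-k}T$ and $t_k=T-\tau_k$ for $k\ge1$.

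**Lemma 6.2.** *For each $x\in M$ there is a positive solution $u=(4\pi\tau)^{-n/2}e^{-f}$ of the conjugate heat equation on $M\times(0,T)$ such that*

$$u\le C\tau^{-n/2},\qquad\int_{B_{t_k}(x,C\sqrt{\tau_k})}u\,dg_{t_k}\ge\tfrac12\quad\text{for all }k,\tag{6.2}$$

$$\int_{T/2}^T\tau\int_M\Big|\operatorname{Ric}+\nabla^2f-\frac g{2\tau}\Big|^2u\,dg_t\,dt<\infty.\tag{6.3}$$

*Proof.* By Lemma 2.1, a subsequence of $K(x,t_m;\cdot,\cdot)$ converges smoothly as $m\to\infty$. The limit is a solution $u\le C\tau^{-n/2}$ of unit mass, and it is positive by the strong maximum principle.

Perelman's entropy of a conjugate heat kernel is nonpositive [P, §9]. So $\mathcal W(g_t,f,\tau)\le0$, and the monotonicity formula [P, §3] gives (6.3).

Let $U$ be the ball provided by Lemma 6.1 for $t_0=t_m$. Lemma 2.1 gives $\nu_{x,t_{m+1};t_m}(U)\ge c$. By the variance bound in (T4)(b), some $z\in U$ satisfies $\int d_{t_m}(z,\cdot)^2\,d\nu_{x,t_{m+1};t_m}\le C\tau_m$. Hence

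$$W_{t_m}(\nu_{x,t_{m+1};t_m},\delta_x)\le C\sqrt{\tau_m}.$$

By monotonicity of the Wasserstein distance,

$$W_{t_k}(\nu_{x,t_{m+1};t_k},\nu_{x,t_m;t_k})\le C\sqrt{\tau_m}\qquad\text{for }m\ge k.$$

Summing over $m$ gives $\int d_{t_k}(x,\cdot)\,u\,dg_{t_k}\le C\sqrt{\tau_k}$. This implies (6.2). ∎

The next lemma localizes an argument of Ni [N] for shrinkers with nonnegative Ricci curvature. That argument is also used in [H].

**Lemma 6.3.** *Let $\delta>0$ and $L\ge L(n,v,\delta)$. For each $x\in M$ and all $t$ close enough to $T$, there is $y\in B_t(x,2D\sqrt\tau)$ with $\tau R(y,t)\le\delta$.*

*Proof.* Otherwise there are flows with $L_i\to\infty$ and points $x_i$ for which the conclusion fails at times arbitrarily close to $T_i$. Let $u_i$ be given by Lemma 6.2. Choose a time $T_i-\sigma_i$ at which the conclusion fails, with $\sigma_i\le T_i/4$ so small that the part of (6.3) over $[T_i-2\sigma_i,T_i)$ is at most $1/i$. Translate and rescale so that $T_i=0$ and $\sigma_i=1$.

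Lemma 6.1 gives $y_i\in B_{-2}(x_i,\sqrt2D)$ with $|\mathrm{Rm}|\le1$ on $B_{-2}(y_i,c)\times[-2,0)$. Near $y_i$ the flows subconverge smoothly to a flow on $U\times(-2,0)$, where $U$ is a connected neighbourhood of a point $y$. The limit has $\operatorname{Ric}\ge0$ and $|\mathrm{Rm}|\le1$.

By (6.2), the $u_i$ subconverge smoothly to a solution $u\ge0$. We check that $u>0$. Given $t\in(-2,0)$, choose one of the rescaled times $t_k$ with $|t|/4\le|t_k|\le|t|/2$. By (6.1), $d_{t_k}(x_i,y_i)\le2D$ for large $i$. So Lemma 2.1 and (6.2) give

$$u_i(y_i,t)=\int K(z,t_k;y_i,t)\,u_i(z,t_k)\,dg_{t_k}(z)\ge c(n,v,t)>0.$$

The strong maximum principle now gives $u>0$ on $U\times(-2,0)$.

By the choice of $\sigma_i$, the limit satisfies $\operatorname{Ric}+\nabla^2f=g/2\tau$, where $\tau=-t$. This implies

$$\nabla R=2\operatorname{Ric}(\nabla f),\qquad\Delta R+2|\operatorname{Ric}|^2=R/\tau+\langle\nabla R,\nabla f\rangle.$$

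Hence

$$\partial_t(\tau R)=2\tau\operatorname{Ric}(\nabla f,\nabla f)\ge0.$$

Since $R$ is bounded, $\tau R\to0$ as $t\to0$. Therefore $R(y,-1)\le0$. But for large $i$ we have $y_i\in B_{-1}(x_i,2D)$, and so $R(y_i,-1)>\delta$. This is a contradiction. ∎

**Lemma 6.4.** *Let $\varepsilon,A>0$ and $L\ge L(n,v,\varepsilon,A)$. For each $x\in M$ and all $t$ close enough to $T$, we have $|\operatorname{Ric}|\le\varepsilon/\tau$ on $B_t(x,A\sqrt\tau)$.*

*Proof.* Put $r=\sqrt\tau/2$. On $[t-2r^2,t+2r^2]$ the flow is $v$-controlled at scale $Lr$. Lemma 6.3 gives a point $y$ with $d_{t+r^2}(x,y)\le4Dr$ and $r^2R(y,t+r^2)\le\delta$. By (6.1), every $z\in B_t(x,A\sqrt\tau)$ satisfies $d_{t+r^2}(z,y)\le4(A+D)r$.

Choose $\delta$ from Theorem C for the parameters $4(A+D)$ and $\varepsilon/4$, and require also that $L^{-2}\le\delta$. Then Theorem C applies to the flow rescaled by $r$. ∎

It remains to pass from $\operatorname{Ric}$ to $\mathrm{Rm}$. The following argument is a local version of Wang's gap theorem [W2].

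*Proof of Theorem B.* By the standard injectivity radius estimate, there is $c_1=c_1(n,v)\in(0,1)$ with the following property. If $g_s$ is $v$-controlled at scale $r$ and $r\le\rho(x,s)$, then

$$|B_s(x,r')|_s\ge(1-\delta_0/2)\,\omega_nr'^n\qquad\text{for }r'\le c_1r.\tag{6.4}$$

Put

$$A_0=\frac1{c_1\delta_0},\qquad\lambda=\frac1{8A_0},\qquad A=\frac1{\lambda\delta_0}.$$

Choose $\varepsilon$ small, and then $L\ge\max\{A_0,\delta_0^{-2}\}$ large, so that Lemma 6.4 applies and

$$\lambda^{2n\varepsilon+2n/L^2}(1-\delta_0/2)\ge1-\delta_0.\tag{6.5}$$

These choices depend only on $n$ and $v$.

Fix $x\in M$. We claim that $\rho(x,s)\ge A_0\sqrt{T-s}$ for some $s<T$. Let $s$ be so close to $T$ that the conclusion of Lemma 6.4 holds from time $s$ on. Suppose that $r=\rho(x,s)<A_0\sqrt{T-s}$. Define $s'$, $\sigma$ and $s''$ by

$$T-s'=\lambda^2(T-s),\qquad\sigma=\frac r{2A_0},\qquad s''=s'-\sigma^2.$$

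Since $\sigma<\frac12\sqrt{T-s}$, we have $s''\ge s$. Let $\Omega=B_s(x,\lambda^{2/L^2}\sigma/\delta_0)$. By (6.1),

$$\Omega\subset B_t(x,\sigma/\delta_0)\subset B_t(x,A\sqrt{T-t})\qquad\text{for }t\in[s,s'].$$

Thus $R\le n\varepsilon/(T-t)$ on $\Omega\times[s,s']$, and $|\Omega|_{s''}\ge\lambda^{2n\varepsilon}|\Omega|_s$. Since $\sigma/\delta_0=c_1r/2$, the inequalities (6.4) and (6.5) give

$$|B_{s''}(x,\sigma/\delta_0)|_{s''}\ge(1-\delta_0)\,\omega_n(\sigma/\delta_0)^n.$$

The Ricci hypothesis of (T2) also holds at time $s''$, because $T-s''\ge\sigma^2$ and $L\ge\delta_0^{-2}$. Hence $|\mathrm{Rm}|\le2\sigma^{-2}$ on $B_{s'}(x,\sigma)$. It follows that $\rho(x,s')\ge\sigma/2=2\lambda r$, that is,

$$\frac{\rho(x,s')}{\sqrt{T-s'}}\ge2\,\frac{\rho(x,s)}{\sqrt{T-s}}.$$

The ratio is positive, so after finitely many repetitions it reaches $A_0$. This proves the claim.

At such a time $s$, apply (6.4) with $r=A_0\sqrt{T-s}$. It shows that (T2) applies at $(x,s)$ with parameter $\sqrt{T-s}$. As in Lemma 6.1, the curvature is then bounded up to time $T$ on a fixed neighbourhood of $x$. Finitely many such neighbourhoods cover $M$. So $|\mathrm{Rm}|$ is bounded on $M\times[0,T)$, and the flow extends by [Ha]. ∎

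## 7. Proofs of Theorem A and the Corollary

*Proof of Theorem A.* By (2.1), the diameter of $g_t$ is bounded on $[0,T)$. Bishop–Gromov and the lower bound on the total volume give $v,\ell>0$ such that every $g_t$ is $v$-controlled at scale $\ell$. Since $L(n,v)\sqrt{T-t}\le\ell$ for $t$ near $T$, Theorem B applies. ∎

*Proof of the Corollary.* It suffices to bound the volume below, which is a standard consequence of [P]. The lowest eigenvalue of $-4\Delta+R$ on $(M,g_t)$ is nonpositive. Otherwise the conformal Laplacian would be positive, and $M$ would carry a metric of positive scalar curvature. Testing $\mathcal W$ with the first eigenfunction and using Jensen's inequality gives

$$\mu(g_t,1)\le\log\operatorname{Vol}(M,g_t)-\tfrac n2\log(4\pi)-n.$$

By monotonicity, $\mu(g_t,1)\ge\mu(g_0,1+t)$, which is bounded below for $t\in[0,T]$. Thus (1.1) holds for some $A$, and Theorem A applies. ∎

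## References

* [B] R. Bamler, *Entropy and heat kernel bounds on a Ricci flow background*, arXiv:2008.07093.
* [CC] J. Cheeger and T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996); *On the structure of spaces with Ricci curvature bounded below I, III*, J. Differential Geom. 46 (1997), 54 (2000).
* [CM] F. Cavalletti and A. Mondino, *Almost Euclidean isoperimetric inequalities in spaces satisfying local Ricci curvature lower bounds*, IMRN (2020); arXiv:1703.02119.
* [CN] J. Cheeger and A. Naber, *Lower bounds on Ricci curvature and quantitative behavior of singular sets*, Invent. Math. 191 (2013).
* [Co] T. Colding, *Ricci curvature and volume convergence*, Ann. of Math. 145 (1997).
* [CY] X. Chen and F. Yuan, *A note on Ricci flow with Ricci curvature bounded below*, J. Reine Angew. Math. 726 (2017).
* [DWZ] Y. Deng, G. Wang and Y. Zhang, *Ancient Ricci flows with nonnegative Ricci curvature*, arXiv:2603.28014.
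* [H] M. Hallgren, *Ricci flow with Ricci curvature and volume bounded below*, Math. Ann. (2024); arXiv:2104.03386. Theorem numbers refer to the arXiv version.
* [Ha] R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17 (1982).
* [LO] I. M. Lopez and T. Ozuch, *Ancient and expanding spin ALE Ricci flows*, arXiv preprint, July 2024.
* [MM] C. Mantegazza and R. Müller, *Perelman's entropy functional at Type I singularities of the Ricci flow*, J. Reine Angew. Math. 703 (2015).
* [N] L. Ni, *Ancient solutions to Kähler–Ricci flow*, Math. Res. Lett. 12 (2005).
* [O1] OpenAI, *Bounded scalar curvature and smooth extension of four-dimensional Ricci flow*, preprint, September 2026, github.com/openai/math.
* [O2] OpenAI, *A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup*, preprint, September 2026, github.com/openai/math.
* [P] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.
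* [S] N. Šešum, *Curvature tensor under the Ricci flow*, Amer. J. Math. 127 (2005).
* [TW] G. Tian and B. Wang, *On the structure of almost Einstein manifolds*, J. Amer. Math. Soc. 28 (2015).
* [W1] B. Wang, *On the conditions to extend Ricci flow*, IMRN (2008).
* [W2] B. Wang, *On the conditions to extend Ricci flow (II)*, IMRN (2012); arXiv:1107.5107.
* [Zq1] Q. S. Zhang, *Some gradient estimates for the heat equation on domains and for an equation by Perelman*, IMRN (2006).
* [Zq2] Q. S. Zhang, *Bounds on volume growth of geodesic balls under Ricci flow*, Math. Res. Lett. 19 (2012).
* [Zz] Z. Zhang, *Ricci lower bound for Kähler–Ricci flow*, arXiv:1110.5954.
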